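\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox,hyperref}

\newcommand{\fA}{\mathfrak A}
\newcommand{\cR}{\mathcal R}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sI}{\mathsf I}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
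\newtheorem{facts}[thm]{Facts}
\newtheorem{rem}[thm]{Remark}
\newtheorem{asmp}{Assumption}
\newtcolorbox{thmbox}{colback=white,colframe=cyan,fonttitle=\bfseries,title=Theorem,sharp corners,boxrule=1pt}

\title{Symmetry Defects of Gapped Ground States: Existence, Rigidity and Modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a translation-invariant gapped ground state in two dimensions obeying the area law, the defects of any on-site symmetry $G$ form a faithfully graded $G$-crossed braided extension of a unitary modular tensor category. Defects exist for every group element, including those that permute anyons. All graded components have the same finite dimension, which is the Jones index of the two-cone inclusion. Haag duality, the split property and finiteness of this index are derived, not assumed. This strengthens a theorem of Kawagoe, Vadnerkar and Wallick, who obtained a $G$-crossed braided $\mathrm W^*$-tensor category assuming bounded spread Haag duality.
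\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The anyons of a gapped two-dimensional spin system are expected to form a unitary modular tensor category (UMTC). Given an on-site symmetry $G$, the symmetry defects are expected to extend this UMTC to a faithfully graded $G$-crossed braided category \cite{BBCW}. Kawagoe, Vadnerkar and Wallick \cite{KVW} formulated this prediction in the DHR framework. Assuming bounded spread Haag duality, they proved that defect representations form a $G$-crossed braided $\mathrm W^*$-tensor category.

That theorem does not say whether a $g$-defect exists for $g\ne1$, whether defects have duals or are finite in number, or whether the braiding of anyons is nondegenerate. Its hypotheses do not even imply existence, as we show in Section~\ref{sec:nodefect}. In the examples of \cite{KVW}, and in the related work \cite{GO}, a domain wall is erased by an automorphism, and symmetries that permute anyons are not covered. We answer these questions, and remove the duality hypothesis, for translation-invariant gapped states with an area law. The precise statement is Corollary~\ref{cor:main}.

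\begin{thmbox}
Let $\omega$ be a translation-invariant gapped ground state of a finite-range interaction in two dimensions, obeying the area law and invariant under an on-site action of $G$. Then its anyons form a UMTC, and its dualizable defects form a faithfully graded $G$-crossed braided extension of this UMTC. Every defect is a direct sum of dualizable ones.
\end{thmbox}

By the recent area law of \cite{OAI}, the entropy hypothesis is automatic for thermodynamic limits of unique, uniformly gapped ground states on squares. We do not prove it for arbitrary infinite-volume gapped states.

The proof has two independent halves. The first involves no symmetry (Theorem~\ref{thm:gapped}).

\begin{thmbox}
A translation-invariant gapped ground state obeying the area law is completely rational. That is, it satisfies Haag duality for almost all cones and the split property for disjoint cones, and its two-cone inclusions have finite index.
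\end{thmbox}

Haag duality has been proved for solvable models \cite{Naa12,OPR}, under the exact entanglement bootstrap axioms \cite{KO}, and under an entropy formula with vanishing corrections \cite{LvL}. Its approximate version is stable within a phase \cite{Oga} and is equivalent to exact duality for almost all cones \cite{AHD}. To our knowledge none of the three properties had been derived in two dimensions from a gap and the plain bound $\sS\le C|\partial|$. The closest result is the entropic criterion of Liu and van Luijk \cite{LvL}: duality holds exactly when a certain conditional mutual information tends to zero. We show that this quantity is bounded, and that boundedness is enough. The entropy estimates borrow ideas from \cite{Has,BH,AHS,BPT,OAI}, as indicated where they occur.

The second half needs neither a Hamiltonian nor translation invariance (Theorem~\ref{thm:rational}).

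\begin{thmbox}
For a $G$-invariant completely rational state, $g$-defects exist for all $g\in G$, irreducible defects are dualizable, and the anyons form a UMTC. In each degree, the squared dimensions of the irreducible defects sum to the two-cone index.
\end{thmbox}

For conformal nets the corresponding results are due to Kawahigashi, Longo and M\"uger \cite{KLM} and to M\"uger \cite{Mug}. We follow \cite{KLM} for the constancy of the index and for the last step of modularity. The conformal proofs use covariance, which a lattice lacks. We replace it by a gluing lemma (Lemma~\ref{lem:glue}), whose conformal analogue in \cite{BDH} is proved with diffeomorphisms. On the lattice, Naaijkens \cite{Naa13} showed that the index bounds the number of sectors, and a direct relation between the index and the total quantum dimension is anticipated in \cite{LvL}.

Section~\ref{sec:setting} fixes the setting and states the results. Section~\ref{sec:category} builds the defect category under approximate Haag duality. Sections~\ref{sec:rational} and~\ref{sec:gapped} prove the two halves above, and Section~\ref{sec:examples} gives examples. The standard results we use are listed in Appendix~\ref{app} and are cited as (A1), (A2), and so on.

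\section{Setting and main results}\label{sec:setting}

Let $\Gamma\subset\mathbb R^2$ be a locally finite set of sites, each carrying a finite-dimensional Hilbert space. Let $\fA$ be the quasi-local algebra and $\fA(X)$ the subalgebra of $X\subseteq\Gamma$. A group $G$, not necessarily finite, acts on-site by automorphisms $\beta_g$. We write $\beta_g^X$ for the action on the sites of $X$ only.

Fix a pure state $\omega$, and identify $\fA$ with its image on the GNS space $\cH$, with cyclic vector $\Omega$. Put
\[
\cR(X)=\fA(X)'',\qquad \hR(X)=\cR(X^c)'.
\]
By purity, $\cR(X)\subseteq\hR(X)$ is an irreducible inclusion of factors. A map on $\fA(X)$ is called \emph{normal} if it extends normally to $\cR(X)$.

\subsection{Setup and general assumptions}

We assume that the ray $R=\{(0,y):y\ge0\}$ contains no site, and measure directions in $S^1=\mathbb R/2\pi\mathbb Z$ counterclockwise from $R$. A set $E\subseteq S^1$ is identified with the set of sites whose direction lies in $E$. An \emph{arc} is a proper closed interval of $S^1$ with nonempty interior, so arcs are cones with apex at the origin. We write $I\Subset J$ if $I$ lies in the interior of $J$. A \emph{two-arc set} is a union of two disjoint arcs.

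An arc $I=[a,b]\subset(0,2\pi)$ is \emph{allowed}. Its left and right sides are $\ell(I)=(0,a)$ and $r(I)=(b,2\pi)$. We write $I<J$ if $I\subset\ell(J)$.

\begin{asmp}\label{as:inf}
The factor $\cR(I)$ is infinite for every arc $I$.
\end{asmp}

\begin{asmp}\label{as:sym}
We have $\omega\circ\beta_g=\omega$ for all $g$. Hence $\beta_g$ extends to $B(\cH)$.
\end{asmp}

\begin{asmp}\label{as:ahd}
We have $\hR(I)\subseteq\cR(J)$ whenever $I\Subset J$.
\end{asmp}

Assumption~\ref{as:ahd} is approximate Haag duality in the form of \cite[Thm.~2.5]{AHD}. It is implied by bounded spread Haag duality.

\begin{defn}
A representation $\rho\colon\fA\to B(\cH)$ is \emph{$g$-localized} in an allowed arc $I$ if $\rho=\beta_g^{r(I)}$ on $\fA(I^c)$. It is a \emph{$g$-defect} if it is $g$-localized in some allowed arc and, for every allowed arc $I$, is unitarily equivalent to a representation $g$-localized in $I$. Let $\cC_g$ be the category of $g$-defects and intertwiners, and let $\cC=\bigoplus_g\cC_g$. We write $\cC^f$ for the full subcategory of dualizable objects.
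\end{defn}

Each allowed cone of \cite{KVW} lies in one of ours, and contains one of ours up to finitely many sites. So under the assumptions of \cite{KVW}, $\cC$ is equivalent to their category of $G$-defect representations. In particular $\cC_1$ is the category of anyon representations.

\begin{defn}\label{def:cr}
The state $\omega$ is \emph{completely rational} if Assumption~\ref{as:inf} holds and there is a dense set of directions, containing no site, such that arcs with endpoints in this set (\emph{regular} arcs) satisfy the following.
\begin{enumerate}[label=(CR\arabic*)]
\item Haag duality: $\hR(I)=\cR(I)$.
\item The split property: if $I\cap J=\emptyset$, multiplication gives an isomorphism $\cR(I)\vt\cR(J)\cong\cR(I\cup J)$.
\item Finite index: $[\hR(E):\cR(E)]<\infty$ for two-arc sets $E$.
\end{enumerate}
\end{defn}

The name is taken from \cite{KLM}. Note that (CR1) implies Assumption~\ref{as:ahd}.

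\begin{defn}\label{def:gap}
Let $\Gamma=(\mathbb Z+\frac12)^2$, with local dimension $q\ge2$. Let $(h_Z)$ be a uniformly bounded interaction of finite range $r_0$. A state $\omega$ is a \emph{gapped ground state} if, for some $\Delta>0$ and all local $a$,
\begin{equation}\label{eq:gap}
\sum_Z\omega(a^*[h_Z,a])\ge\Delta\bigl(\omega(a^*a)-|\omega(a)|^2\bigr).
\end{equation}
It obeys the \emph{area law} if its entropy on every square of side $s$ is at most $C_0s$, for some constant $C_0$.
\end{defn}

A gapped ground state is pure, and its GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge\Delta(1-|\Omega\rangle\langle\Omega|)$.

\subsection{Main results}

\begin{thm}\label{thm:crossed}
Under Assumptions~\ref{as:inf}--\ref{as:ahd}, $\cC$ is a strict $G$-crossed braided $\mathrm W^*$-tensor category.
\end{thm}

\begin{thm}\label{thm:rational}
Let $\omega$ be $G$-invariant and completely rational. Then $\mu=[\hR(E):\cR(E)]$ is the same for all regular two-arc sets $E$, and the following hold for every $g\in G$.
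\begin{enumerate}
\item There exists a $g$-defect.
\item Every $g$-defect is a countable direct sum of irreducible ones, and these are dualizable.
\item There are finitely many classes of irreducible $g$-defects $\rho$, and $\sum_\rho d(\rho)^2=\mu$.
\item The category $\cC_1^f$ is a UMTC.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:gapped}
Every translation-invariant gapped ground state obeying the area law is completely rational.
\end{thm}

\begin{cor}\label{cor:main}
The conclusions of Theorems~\ref{thm:crossed} and~\ref{thm:rational} hold for a translation-invariant, $G$-invariant state $\omega$ in either of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $\omega$ is a gapped ground state obeying the area law.
\item $\omega$ is a weak$^*$ limit of the ground states of Hamiltonians $H_n$ on squares exhausting $\Gamma$. Here the $H_n$ have unique ground states, a uniform gap, and uniformly bounded range and strength, and each term is eventually independent of $n$.
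\end{enumerate}
\end{cor}

\begin{proof}
Case (a) combines the three theorems. In case (b), inequality \eqref{eq:gap} passes to the limit. By \cite[Thm.~1.1]{OAI}, the entropy of any set in the ground state of $H_n$ is at most a constant times its edge boundary. The constant depends only on the local dimension, range, strength and gap. Hence the area law also passes to the limit.
\end{proof}

Case (b) is the only place where we rely on a theorem of the preprint \cite{OAI}.

\begin{rem}\label{rem:cons}
For finite $G$, the category $\cC^f$ is thus a $G$-crossed braided extension of a UMTC in the sense of \cite{ENO}, and the algebraic theory applies. The $H^3$ and $H^4$ obstructions vanish \cite{ENO}. The gauged category $(\cC^f)^G$ is a UMTC of dimension $|G|^2\mu$, and the number of irreducible $g$-defects equals the number of anyon types fixed by $g$ \cite{BBCW}.
\end{rem}

\subsection{Constructing defects}

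The following description is only meant to guide the reader. Take two disjoint cones $D$ and $U$. By the split property, some unitary implements $\beta_g$ on one component of the complement of $D\cup U$ and the identity on the other. It creates a defect in $D$ and an antidefect in $U$. For a non-invertible defect one cannot factor this unitary into two halves. Instead we apply the conditional expectation of the two-cone inclusion and trace out $U$. This leaves a completely positive map localized in $D$, and the defect is its Stinespring dilation.

\section{\texorpdfstring{$G$}{G}-defect representations}\label{sec:category}

In this section we impose Assumptions~\ref{as:inf}--\ref{as:ahd} and prove Theorem~\ref{thm:crossed}. The arguments are those of \cite{Mug,KVW}, with angular margins in place of bounded ones.

\subsection{The category of defects}

Let $\mathfrak B=\bigcup_I\cR(I)$, where $I$ runs over allowed arcs. It contains every local operator. Put $\gamma_g(\rho)=\beta_g\rho\beta_g^{-1}$.

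\begin{facts}\label{facts}
Let $I\Subset J$ be allowed arcs.
\begin{enumerate}[label=(F\arabic*)]
\item A defect $\rho$ is normal on $\fA(J)$. If it is localized in $I$, then $\rho(\cR(J))\subseteq\cR(J)$. So $\rho$ defines an endomorphism of $\mathfrak B$.
\item If $\rho,\sigma\in\cC_g$ are localized in $I$, then $\Hom(\rho,\sigma)$ consists of the $T\in\cR(J)$ with $T\rho(x)=\sigma(x)T$ for all $x\in\cR(J)$.
\item The category $\cC_g$ has countable direct sums and subobjects.
\item If $\rho\in\cC_g$ is localized in $I_1$, the defect $\sigma$ is localized in $I_2$, and $I_1<I_2$, then $\rho\sigma=\gamma_g(\sigma)\rho$.
\end{enumerate}
If $\hR(I)=\cR(I)$, one may take $J=I$ in (F1) and (F2).
\end{facts}

\begin{proof}
(F1) Transporting $\rho$ to the right of $J$ shows that it is unitarily implemented on $\fA(J)$. If $\rho$ is localized in $I$, it maps $\fA(I^c)$ onto itself, so $\rho(\fA(I))\subseteq\hR(I)\subseteq\cR(J)$. It also preserves $\fA(J\setminus I)$.

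(F2) An intertwiner commutes with $\fA(I^c)$, so it lies in $\cR(J)$. Conversely, on $\fA(J^c)$ the maps $\rho$ and $\sigma$ agree and take values commuting with $\cR(J)$.

(F3) For sums, transport all summands to one arc and use isometries from its algebra. Let $p\ne0$ be a projection in $\End(\rho)\subseteq\cR(J)$, and let $J\Subset J'$. For an arc $K\subset J'\setminus J$, the corner $p\cR(J')p$ contains the infinite factor $p\cR(K)$. Hence $p=vv^*$ for an isometry $v\in\cR(J')$, and $v^*\rho(\cdot)v$ is localized in $J'$. By transporting $\rho$ first, we can make $J'$ any allowed arc.

(F4) Fix a direction between $I_1$ and $I_2$. If $x$ is local and lies to its left, then $\sigma(x)=x$, and $\gamma_g(\sigma)$ fixes $\rho(x)$ by (F1). If $x$ lies to its right, both sides give $\beta_g\sigma(x)$, again by (F1).
\end{proof}

\subsection{Tensor product and braiding}

\begin{proof}[Proof of Theorem~\ref{thm:crossed}]
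Set $\rho\otimes\sigma=\rho\sigma$, $T\otimes S=T\rho(S)$ and $\gamma_g(T)=\beta_g(T)$. If $\rho$ and $\sigma$ are $g$- and $h$-localized in $I$, then $\rho\sigma$ is $gh$-localized and $\gamma_k(\rho)$ is $kgk^{-1}$-localized in $I$. If $u$ and $v$ transport $\rho$ and $\sigma$, then $u\rho(v)$ and $\beta_k(u)$ transport $\rho\sigma$ and $\gamma_k(\rho)$. Morphism spaces are weakly closed, all operations are normal by (F1), and the unit is simple by purity. With (F3), this gives a strict $G$-crossed $\mathrm W^*$-tensor category.

For $\rho\in\cC_g$, choose a unitary $u\colon\rho\to\tilde\rho$ with $\tilde\rho$ localized to the left of $\sigma$. By (F4),
\[
c_{\rho,\sigma}=\gamma_g(\sigma)(u^*)\,u
\]
is a unitary morphism $\rho\sigma\to\gamma_g(\sigma)\rho$. By (F2), $\gamma_g(\sigma)$ fixes every intertwiner between defects localized to the left of $\sigma$. Hence $c$ is independent of the choices and natural in $\rho$. For $T\colon\sigma_1\to\sigma_2$, choose $\tilde\rho$ to the left of both. Then $\tilde\rho(T)=\beta_g(T)$, which gives naturality in $\sigma$.

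The identities $\beta_k(c_{\rho,\sigma})=c_{\gamma_k\rho,\gamma_k\sigma}$ and $c_{\rho,\sigma\tau}=\gamma_g(\sigma)(c_{\rho,\tau})c_{\rho,\sigma}$ are immediate from the formula. Finally let $\tau\in\cC_h$, with transporter $v$. Transport $\rho\tau$ by $\tilde\rho(v)u$, and use $\gamma_{gh}(\sigma)\tilde\rho=\tilde\rho\gamma_h(\sigma)$. This gives
\[
c_{\rho\tau,\sigma}=\gamma_{gh}(\sigma)(u^*)\,\tilde\rho(c_{\tau,\sigma})\,u=c_{\rho,\gamma_h(\sigma)}\,\rho(c_{\tau,\sigma}).\qedhere
\]
\end{proof}

\section{Completely rational states}\label{sec:rational}

We now prove Theorem~\ref{thm:rational}. All arcs in this section are regular. Their endpoints carry no sites, so we identify $E^c$ with its closure. For arcs $I\subseteq J$, (CR1) gives
\begin{equation}\label{eq:rel}
\cR(J)\cap\cR(J\setminus I)'=\cR(I^c)'=\cR(I).
\end{equation}

\subsection{The two-cone inclusion}

For a two-arc set $E$, let $\cE_E\colon\hR(E)\to\cR(E)$ be the unique normal conditional expectation. Bases are understood as in (A2).

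\begin{lem}\label{lem:index}
The index $\mu$ does not depend on $E$. If $\tilde E$ is obtained by enlarging the two arcs of $E$, then $\cE_{\tilde E}$ restricts to $\cE_E$, and a basis for $\cE_E$ is a basis for $\cE_{\tilde E}$.
\end{lem}

\begin{proof}
The first two claims are proved as in \cite{KLM}. By bimodularity, $\cE_{\tilde E}$ maps $\hR(E)$ into $\cR(\tilde E)\cap\cR(\tilde E\setminus E)'$. This algebra is $\cR(E)$, by (CR2), \eqref{eq:rel} and the commutation theorem for tensor products. So $\cE_{\tilde E}$ restricts to $\cE_E$, and the Pimsner--Popa inequality gives $\mu_E\le\mu_{\tilde E}$. Taking commutants gives $\mu_E=\mu_{E^c}$, so also $\mu_{\tilde E}=\mu_{\tilde E^c}\le\mu_{E^c}=\mu_E$. Any two two-arc sets are joined by a chain of such inclusions.

Let $(b_i)$ be a basis for $\cE_E$, and let $e$ be the Jones projection of $\cE_{\tilde E}$. Then $p=\sum_ib_ieb_i^*$ is a projection, since $\sum_ib_i\cE_E(b_i^*b_j)=b_j$. The dual expectation sends $p$ to $\mu^{-1}\sum_ib_ib_i^*=1$. So $p=1$, which says that $(b_i)$ is a basis for $\cE_{\tilde E}$.
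\end{proof}

\subsection{Existence of defects}

For arcs $D\Subset K$, write $K=K_-\cup D\cup K_+$ in counterclockwise order. For disjoint arcs $D,U$, let $L_-$ and $L_+$ be the components of $(D\cup U)^c$ that precede and follow $D$. By (CR2) and (A1), there is a unitary $u=u_g(D,U)$ with
\[
u^*ab\,u=a\,\beta_g(b),\qquad a\in\fA(L_-),\ b\in\fA(L_+).
\]
It normalizes $\fA(X)$ for every $X\subseteq L_-\cup L_+$. Hence it normalizes $\hR(E)$ for every $E\supseteq D\cup U$.

\begin{lem}[Gluing]\label{lem:glue}
Let $D\Subset J$ be allowed arcs. If a representation $\rho$ is $g$-localized in $D$ and normal on $\fA(J)$, then it is a $g$-defect.
\end{lem}

\begin{proof}
By (CR1), $\rho(\fA(D))\subseteq\cR(D)$. For any arc $K\Supset D$, allowed or not, define a representation of $\fA(K)$ by
\[
\rho_K(axb)=a\,\rho(x)\,\beta_g(b),\qquad a\in\fA(K_-),\ x\in\fA(D),\ b\in\fA(K_+).
\]

\emph{Step 1: $\rho_K$ is normal.} Shrinking $J$, we may assume $J\subseteq K$. By (A1), $\rho_J=V^*(\cdot)V$ for a unitary $V$. Choose an arc $U$ disjoint from $K$, and put $E=D\cup U$ and $u=u_g(D,U)$. The unitaries $u$ and $V$ implement the same automorphism of $\fA(J\setminus D)$, so $u^*V\in\hR(D\cup J^c)$. By Lemma~\ref{lem:index}, a basis $(b_i)\subset\hR(E)$ gives an expansion
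\[
V=\sum_iW_im_i,\qquad W_i=ub_i,\qquad m_i\in\cR(D\cup J^c)=\cR(D)\vt\cR(J^c).
\]
For $x\in\fA(D)$ we have $W_i^*xW_j\in\hR(E)$. Applying $\cE_{D\cup J^c}$ to $\rho(x)=V^*xV$ gives
\begin{equation}\label{eq:expand}
\rho(x)\otimes1=\sum_{i,j}m_i^*\,\cE_E(W_i^*xW_j)\,m_j\quad\text{in }\cR(D)\vt\cR(J^c).
\end{equation}
For $y\in\cR(K)$ we have $W_i^*yW_j\in\hR(K\cup U)$. Regard both $\cR(K)\vt\cR(U)$ and $\cR(D)\vt\cR(J^c)$ as subalgebras of the \emph{abstract} tensor product $\cR(K)\vt\cR(J^c)$. Then
\[
\Psi(y)=(\id\otimes\omega)\Bigl(\sum_{i,j}m_i^*\,\cE_{K\cup U}(W_i^*yW_j)\,m_j\Bigr)
\]
is a normal map on $\cR(K)$. Take $y=axb$ as above. Since the $b_i$ commute with $\fA(E^c)$,
\[
\cE_{K\cup U}(W_i^*yW_j)=\bigl(a\beta_g(b)\otimes1\bigr)\,\cE_E(W_i^*xW_j).
\]
In the abstract tensor product, $a\beta_g(b)\otimes1$ commutes with every $m_i$. So \eqref{eq:expand} gives $\Psi(y)=\rho_K(y)$.

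\emph{Step 2: transport.} Let $L$ be an allowed arc disjoint from $D$, and put $K=L^c$. On $\fA(K)$, the map $\rho\circ(\beta_g^{r(L)})^{-1}$ equals $\rho_K$ if $D<L$, and $\rho_K\circ\beta_g^{-1}$ if $L<D$. It is therefore normal, and its commutant contains $\cR(L)$. By (A1), $\rho$ is equivalent to a representation $g$-localized in $L$. That representation is normal on a neighborhood of $L$, because $\rho$ is, so the argument can be repeated from $L$. Two such moves reach any allowed arc.
\end{proof}

\begin{lem}[Dilation]\label{lem:dilate}
Let $D\Subset J$ be allowed arcs. Let $\Phi\colon\cR(J)\to\cR(J)$ be a normal unital completely positive map that equals $\id$ on $\fA(J_-)$ and $\beta_g$ on $\fA(J_+)$. Then $\Phi=V^*\sigma(\cdot)V$ for a $g$-defect $\sigma$ localized in $D$ and an isometry $V\in\cR(D)$.
\end{lem}

\begin{proof}
The algebras $\fA(J_\pm)$ lie in the multiplicative domain of $\Phi$, so $\Phi(\cR(D))\subseteq\cR(D)$ by \eqref{eq:rel}. Hence $xb\mapsto\Phi(x)\beta_g^{r(D)}(b)$, for $x\in\fA(D)$ and $b\in\fA(D^c)$, defines a unital completely positive map on $\fA$. It agrees with $\Phi$ on $\fA(J)$.

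Let $(\sigma,V)$ be its minimal Stinespring dilation. Then $\sigma(b)V=V\beta_g^{r(D)}(b)$ for $b\in\fA(D^c)$, so the vectors $\sigma(x)V\xi$ with $x\in\fA(D)$ and $\xi\in\cH$ are total. Between two such vectors, $\sigma(b)$ and $\sigma(y)$, for $y\in\fA(J)$, have matrix coefficients
\[
\langle\xi',\Phi(x'^*x)\beta_g^{r(D)}(b)\xi\rangle\qquad\text{and}\qquad\langle\xi',\Phi(x'^*yx)\xi\rangle.
\]
Thus $\sigma\circ(\beta_g^{r(D)})^{-1}$ is normal on $\fA(D^c)$, and $\sigma$ is normal on $\fA(J)$. In particular $\sigma(\fA(D))''$ is infinite. By (A1) we may assume that $\sigma$ acts on $\cH$ and is $g$-localized in $D$. Then $V\in\hR(D)=\cR(D)$, and Lemma~\ref{lem:glue} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}(1)]
Choose allowed arcs $D\Subset J$ and an arc $U$ disjoint from $J$, and let $u=u_g(D,U)$. The map
\[
\Phi(y)=(\id\otimes\omega)\,\cE_{J\cup U}(u^*yu),\qquad y\in\cR(J),
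\]
satisfies the hypotheses of Lemma~\ref{lem:dilate}.
\end{proof}

\subsection{Semisimplicity and duals}

\begin{proof}[Proof of Theorem~\ref{thm:rational}(2)]
Choose allowed arcs $D_0\Subset D<U$, and put $E=D\cup U$. Let $\rho\in\cC_g$ be localized in $D_0$, and let $\rho'=\Ad T\circ\rho$ be localized in $U$. Put $Z=\End(\rho)\subseteq\cR(D_0)$. Then $TZT^*=\End(\rho')=\rho'(\cR(U))'\cap\cR(U)$ by (F2).

Both $\rho$ and $\rho'$ map $\fA(E^c)$ onto itself, so $T$ normalizes $\hR(E)$. For $x\in\cR(D)$, the operator $TxT^*$ commutes with $T\rho(\fA(U))T^*=\rho'(\fA(U))$. Therefore
\[
\Phi(x):=\cE_E(TxT^*)\in\cR(D)\vt\End(\rho').
\]
For $z\in Z$ we have $\Phi(z)=TzT^*$. So $x\mapsto T^*(\omega\otimes\id)(\Phi(x))T$ is a normal conditional expectation of $\cR(D)$ onto $Z$. By (CR1), (CR2) and (A1), there is a type I factor between $\cR(D_0)$ and $\cR(D)$. Restricting the expectation to it, we see from (A5) that $Z$ is atomic. Hence $\rho$ is a countable direct sum of irreducible defects.

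Now let $\rho$ be irreducible. Then $\Phi$ maps $\cR(D)$ to itself, and $\Phi\rho(x)=\rho'(x)=x$. So $\rho\Phi=T^*\Phi(\cdot)T$ is a conditional expectation onto $\rho(\cR(D))$, and it satisfies $\rho\Phi(x)\ge\mu^{-1}x$ for $x\ge0$. By (A2) and (A3), $\rho|_{\cR(D)}$ has an irreducible conjugate $\bar\rho\in\End(\cR(D))$.

Since $\Phi\rho=\id$, the map $\Phi$ equals $\id$ on the left part of $D\setminus D_0$ and $\beta_{g^{-1}}$ on the right part. By Lemma~\ref{lem:dilate}, $\Phi=V^*\sigma(\cdot)V$ with $\sigma\in\cC_{g^{-1}}$. From $V^*\sigma\rho(x)V=x$ we get $V\in\Hom(\id,\sigma\rho)$ in $\End(\cR(D))$. By Frobenius reciprocity, $\bar\rho$ is contained in $\sigma|_{\cR(D)}$. By (F2) and (F3), $\bar\rho$ is then the restriction of a subobject of $\sigma$, and the solutions of the conjugate equations are morphisms of $\cC$. Thus $\rho$ is dualizable, with the same dimension as its restriction.
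\end{proof}

\subsection{Dimensions and modularity}

Fix allowed arcs $D<U$, and put $E=D\cup U$, $M=\cR(E)$ and $\widehat M=\hR(E)$. Let $(\rho_i)$ represent the irreducible classes of $\cC_1$, localized in $D$. Let $\rho_i'=\Ad T_i\circ\rho_i$ be localized in $U$. Note that $T_i\in\widehat M$.

\begin{prop}\label{prop:dim}
The family $(\rho_i)$ is finite, $\sum_id(\rho_i)^2=\mu$, and $\widehat M$ is generated by $M$ and the $T_i$.
\end{prop}

\begin{proof}
We compute the spaces $\cW_\tau$ of (A4). Let $\tau\in\End(M)$ be irreducible and $0\ne w\in\cW_\tau$. Then $\cE_E(ww^*)$ is a scalar, which we normalize to $1$, so that $\tau(x)=\cE_E(wxw^*)$. Take an allowed arc $J\Supset D$ disjoint from $U$. Apply Lemma~\ref{lem:dilate} with $g=1$ to $y\mapsto(\id\otimes\omega)\cE_{J\cup U}(wyw^*)$. This gives
\[
(\id\otimes\omega)\tau(x)=V^*\sigma(x)V,\qquad x\in\cR(D),
\]
where $\sigma$ is a direct sum of $\rho_i$'s by part (2).

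For an endomorphism $\alpha$ of a factor $N$, let $L_\alpha$ be the bimodule $L^2(N)$ with left action twisted by $\alpha$. Let $\xi\in L^2(\cR(U))$ represent $\omega$. Then
\[
\tau(x)(\zeta\otimes\xi)\longmapsto\sigma(x)V\zeta,\qquad x\in\cR(D),\ \zeta\in L^2(\cR(D)),
\]
embeds a nonzero $\cR(D)$-sub-bimodule of $L_\tau$ isometrically into $L_\sigma$. So $L_\tau$ contains some $L_{\rho_i}$. The corresponding isotypic component is invariant under both actions of $\cR(U)$, hence is all of $L_\tau$. Thus $L_\tau\cong L_{\rho_i}\otimes\mathcal K$ for an irreducible $\cR(U)$-bimodule $\mathcal K$. By (A1), $\mathcal K\cong L_{\tau'}$ for some $\tau'\in\End(\cR(U))$, and so $\tau\cong\rho_i\otimes\tau'$.

Now consider any $\tau=\rho_i\otimes\tau'$ with $\tau'$ irreducible. Let $w\in\widehat M$, and put $y=T_iw$. The relation $wx=\rho_i(x)w$ for $x\in\cR(D)$ says that $y\in\cR(D)'\cap\widehat M=\cR(U)$. The relation $wz=\tau'(z)w$ for $z\in\cR(U)$ says that $yz=\rho_i'\tau'(z)y$. Hence
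\[
\cW_{\rho_i\otimes\tau'}=T_i^*\Hom\bigl(\id,\rho_i'\tau'\bigr).
\]
This space is one-dimensional if $\tau'$ is conjugate to $\rho_i'|_{\cR(U)}$, and zero otherwise. The endomorphisms $\rho_i\otimes\bar\rho_i'$ are pairwise inequivalent by (F2), and have dimension $d(\rho_i)^2$. All three claims now follow from (A4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}(3) and (4)]
Fix an irreducible $\sigma\in\cC_g$. For every irreducible $\tau\in\cC_g$, Frobenius reciprocity gives
\[
\sum_id(\rho_i)\dim\Hom(\tau,\rho_i\sigma)=d(\tau\bar\sigma)=d(\tau)d(\sigma).
\]
So only finitely many classes $\tau$ exist. Multiplying by $d(\tau)$ and summing gives $\sum_\tau d(\tau)^2=\sum_id(\rho_i)^2=\mu$.

The category $\cC_1^f$ is now a unitary braided fusion category. For modularity it suffices to show that an irreducible $\rho$ with trivial monodromy against all objects is the unit. Choose allowed arcs $I_1<I_2<I_3<I_4$, and put $E=I_1\cup I_3$. Localize $\rho$ in $I_3$, and let $T\in\hR(E)$ transport it to $I_1$.

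Let $\sigma\in\cC_1^f$ be localized in $I_2$, and let $S$ transport it to $\sigma'$ localized in $I_4$. Then $c_{\sigma,\rho}=1$ and $c_{\rho,\sigma}=\sigma(T^*)T$, so $\sigma(T)=T$. Therefore
\[
ST=S\sigma(T)=\sigma'(T)S=TS.
\]
By Proposition~\ref{prop:dim} and Lemma~\ref{lem:index}, these unitaries $S$ together with $\cR(E^c)$ generate $\hR(E^c)$. Hence $T\in\hR(E^c)'=\cR(I_1)\vt\cR(I_3)$. Since $T\rho(x)=xT$ for $x\in\cR(I_3)$, a nonzero slice of $T$ over $\cR(I_1)$ intertwines $\rho$ and $\id$ on $\cR(I_3)$. By (F2), $\rho\cong\id$.
\end{proof}

\section{Gapped ground states}\label{sec:gapped}

We turn to Theorem~\ref{thm:gapped}. Write $\omega_X$ for the marginal on $X$, $\sS$ for entropy, and $\sI$ for mutual information. Let $\sF(\varphi,\psi)=\|\sqrt\varphi\sqrt\psi\|_1$ be the fidelity. For disjoint $X,Y$ put
\[
\sT(X,Y)=\|\omega_{XY}-\omega_X\otimes\omega_Y\|_1,\qquad\sF(X,Y)=\sF(\omega_{XY},\omega_X\otimes\omega_Y).
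\]
For infinite sets, $\sI$ and $\sT$ are suprema over finite subsets and $\sF$ is an infimum.

The goal is the following bound, in which $|x|_\cP=\dist(x,\cP)$.
\begin{itemize}
\item[(MI)] For every $\epsilon\in(0,1)$ and $n\ge1$ there is a constant $C_{\epsilon,n}$ with this property. Let $\cP\subset\mathbb R^2$ have between $1$ and $n$ points. Let $X,Y$ be disjoint, with $\dist(x,Y)\ge\epsilon|x|_\cP$ for all $x\in X$. Then $\sI(X:Y)\le C_{\epsilon,n}$.
\end{itemize}
In words, regions that meet only at a few corners share a bounded amount of information, however large they are.

In Sections~\ref{sec:gapcons}--\ref{sec:corners}, $\omega$ is as in Theorem~\ref{thm:gapped}. The constants $C,c>0$ depend only on $\omega$ and the interaction.

\subsection{Two consequences of the gap}\label{sec:gapcons}

The first lemma combines concentration of the entanglement spectrum \cite{AHS} with clustering, in the spirit of \cite{BH}.

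\begin{lem}\label{lem:far}
For every $\eta>0$ there are integers $K,s_0$ such that $\sI(Q:Y)\le\eta s$ whenever $Q$ is a square of side $s\ge s_0$ and $\dist(Q,Y)\ge Ks$.
\end{lem}

\begin{proof}
Let $\Omega=\sum_i\sqrt{\lambda_i}\,|ii\rangle$ be the Schmidt decomposition across $Q$. Put $k=-\sum_i\log\lambda_i\,|i\rangle\langle i|\in\fA(Q)$. By \eqref{eq:gap}, $2\Delta\operatorname{Var}(k)\le\sum_Z\omega([k,[h_Z,k]])$, and
\[
\omega([k,[h_Z,k]])=-\sum_{i,j}\sqrt{\lambda_i\lambda_j}\,\log^2(\lambda_i/\lambda_j)\,\langle ii|h_Z|jj\rangle.
\]
This vanishes unless $Z$ meets both $Q$ and $Q^c$. In that case, $h_Z$ is a sum of boundedly many bounded products $a\otimes b$. We have $\sqrt{\lambda_i\lambda_j}\log^2(\lambda_i/\lambda_j)\le4(\lambda_i+\lambda_j)$, and the row and column sums of $|a_{ij}b_{ij}|$ are at most $\|a\|\|b\|$. So each such $Z$ contributes at most $C$, and $\operatorname{Var}(k)\le Cs$.

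Fix $m\ge1$. Let $P$ be the spectral projection of $\omega_Q$ for eigenvalues at least $e^{-(C_0+m)s}$. Its rank is at most $e^{(C_0+m)s}$. By the area law and Chebyshev's inequality, $p:=1-\omega(P)\le C/(m^2s)$.

We may take $Y$ finite. Let $\varphi=P\omega_{QY}P/(1-p)$. Applying (A9) to matrix units under $P$ gives, for large $s$,
\[
\|\varphi-\varphi_Q\otimes\omega_Y\|_1\le Cs^2e^{2(C_0+m)s-cKs}.
\]
For $K=K(m)$ large this is at most $e^{-s}$, so $\sI(Q:Y)_\varphi\le1$ by (A7).

Pinching by $P$ leaves $\omega_Q$ and $\omega_Y$ unchanged and raises $\sS(QY)$ by at most $\log2$. The pinched state is a mixture of $\varphi$ with a state of weight $p$. By concavity of conditional entropy,
\[
\sI(Q:Y)\le2\log2+\sI(Q:Y)_\varphi+2ps^2\log q\le C+Cs/m^2.
\]
Choose $m$ large, and then $s_0$.
\end{proof}

The second lemma shows that a weak overlap with the product state becomes closeness once the regions are shrunk. It uses the Gaussian filter of \cite{Has}. An amplification step with the same purpose and a different proof appears in \cite{OAI}.

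\begin{lem}\label{lem:amp}
Let $X\subseteq X'$ and $Y\subseteq Y'$, with $\dist(X',Y')>r_0$. Suppose that $X'$ and $B=\Gamma\setminus(X'\cup Y')$ are finite. Then
\[
\sF(X',Y')\,\sT(X,Y)\le C\sum_{z\in B}e^{-c\,d_z},\qquad d_z=\dist(z,X\cup Y).
\]
\end{lem}

\begin{proof}
Let $a\in\fA(X\cup Y)$ be local and self-adjoint, with $\|a\|\le1$. Let $\alpha_t$ be the dynamics, and let $\alpha'_t$ be generated by the terms inside $X'$ or inside $Y'$. Every other term that meets $X'\cup Y'$ also meets $B$. By Duhamel's formula and (A9),
\[
\|\alpha_t(a)-\alpha_t'(a)\|\le C|t|\sum_{z\in B}\min\{1,e^{v|t|-d_z}\}.
\]
Let $l=\min_zd_z$, let $f$ be the centered Gaussian density of variance $l$, and put
\[
\tilde a=\int f(t)\,\alpha_t'(a)\,dt\in\fA(X'\cup Y').
\]
The vector $\int f(t)\alpha_t(a)\Omega\,dt=e^{-lH^2/2}a\Omega$ is within $e^{-l\Delta^2/2}$ of $\omega(a)\Omega$. Splitting the error integral for $z$ at $|t|=d_z/2v$, and using $d_z\ge l$, we obtain
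\[
\|(\tilde a-\omega(a))\Omega\|\le\theta:=C\sum_{z\in B}e^{-cd_z}.
\]

Now take two uncoupled copies of the system. Embed $\fA(X')$ in the first and $\fA(Y')$ in the second. The state $\omega\otimes\omega$ has the same gap, and it restricts to $\omega'=\omega_{X'}\otimes\omega_{Y'}$. The truncated dynamics is again $\alpha'_t$, so the same estimate holds with the \emph{same} $\tilde a$:
\[
\|(\tilde a-\omega'(a))\Omega\otimes\Omega\|\le\theta.
\]
Approximate $\tilde a$ by a local self-adjoint element. By Uhlmann's theorem, the marginals of $\omega$ and $\omega'$ on its support have purifications $\xi,\xi'$ with $\langle\xi,\xi'\rangle\ge\sF(X',Y')$. Evaluating $\langle\xi,\tilde a\xi'\rangle$ from both sides gives $\sF(X',Y')\,|\omega(a)-\omega'(a)|\le2\theta$.
\end{proof}

\subsection{Entropy is local to leading order}

\begin{lem}\label{lem:strip}
For every $w\ge1$ and $\eta>0$ there is $W$ with the following property. For all large $L$, every horizontal or vertical $L\times w$ rectangle $A$ satisfies $\sI(A:Y)\le\eta L$ whenever $\dist(A,Y)\ge W$.
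\end{lem}

\begin{proof}
Take $K$ and $s_0\ge w$ from Lemma~\ref{lem:far}, applied with $\eta/3$. Put $k=2K+1$. Choose $n$ with $2w(1-1/k)^n\log q\le\eta/3$, and let $W=k^ns_0$.

Cut $A$ into blocks of length $W$, with a remainder shorter than $W$. Cut each block into $k$ equal parts and select the middle one. Treat the other parts as new blocks, and continue for $n$ rounds in all. List the selected pieces $A_1,A_2,\dots$ by increasing length $l_i\ge s_0$.

Each $A_i$ lies in a square of side $l_i$ at distance at least $Kl_i$ from $Y$ and from all later pieces, since those lie outside its parent block. By the chain rule,
\[
\sI\Bigl(\bigcup_iA_i:Y\Bigr)\le\sum_i\sI\Bigl(A_i:Y\cup\bigcup_{j>i}A_j\Bigr)\le\eta L/3.
\]
The unselected sites number at most $wL(1-1/k)^n+wW$, and each adds at most $2\log q$. For large $L$ they add at most $2\eta L/3$ in total.
\end{proof}

Let $a^h_w$ be the entropy per unit length of a long horizontal strip of width $w$. It exists by translation invariance and subadditivity, and $a^h_w\le C_0$ by the area law. By strong subadditivity it is concave in $w$, so it increases to a limit $a^h$. Define $a^v$ likewise for vertical strips. An \emph{$s$-grid} is a tiling of $\Gamma$ by squares of side $s$. For an edge $e$ of the grid, put $a_e=a^h$ or $a^v$ according to its direction.

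\begin{lem}\label{lem:edges}
For every $\eta>0$ and all large $s$, any disjoint finite unions $P,P'$ of $s$-grid squares satisfy
\[
\sI(P:P')\ge s\sum_e(a_e-\eta),
\]
where $e$ runs over the grid edges shared by $P$ and $P'$.
\end{lem}

\begin{proof}
Fix $w$ with $2a_w-a_{2w}\ge a-\eta/4$ in both directions. Take $W$ from Lemma~\ref{lem:strip}, applied with $\eta/4$. Along the middle of each shared edge $e$, place adjacent rectangles $A_e\subseteq P$ and $B_e\subseteq P'$ of width $w$ and length $s-2(W+w)$. For large $s$ we have $\sI(A_e:B_e)\ge s(a_e-\eta/2)$, and rectangles belonging to different edges are at least $W$ apart. Subadditivity and the chain rule give
\[
\sI(P:P')\ge\sum_e\Bigl[\sI(A_e:B_e)-\sI\Bigl(A_e:\bigcup_{e'\ne e}A_{e'}\Bigr)-\sI\Bigl(B_e:\bigcup_{e'\ne e}B_{e'}\Bigr)\Bigr].
\]
Each subtracted term is at most $\eta s/4$.
\end{proof}

\begin{prop}\label{prop:local}
There is a function $\kappa(s)=o(s)$ with the following property. Let $Q$ be an $s$-grid square and $P$ a finite union of other grid squares. Let $Y$ be disjoint from $P$, from $Q$ and from the eight neighbors of $Q$. Then $\sI(Q:Y|P)\le\kappa(s)$.
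\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:square}
\sS(Q)\le s(a^h+a^v)+o(s).
\end{equation}
Fix $\eta>0$, take $K$ from Lemma~\ref{lem:far}, and put $k=K+1$. Let $s$ be large enough for Lemma~\ref{lem:far}, and for Lemma~\ref{lem:edges} with $\eta/k$. In a box of side $mks$, let $P_h$ be the union of every $k$-th row of grid squares, and $P_v$ the union of every $k$-th column. As $m\to\infty$,
\begin{align*}
\sS(P_h)+\sS(P_v)&\le m^2\bigl(ks(a^h+a^v)+o(1)\bigr),\\
\sS(P_h\cap P_v)&\ge m^2\bigl(\sS(Q)-\eta s\bigr),\\
\sS(P_h\cup P_v)&\ge(m-1)^2(k-1)s\,(a^h+a^v-2\eta/k).
\end{align*}
The first line is subadditivity. The second follows from Lemma~\ref{lem:far}, because $P_h\cap P_v$ consists of $m^2$ squares at mutual distance at least $Ks$. For the third, let $P'$ be the union of the $(m-1)^2$ enclosed cells, and combine $\sS(P_h\cup P_v)\ge\frac12\sI(P_h\cup P_v:P')$ with Lemma~\ref{lem:edges}.

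By strong subadditivity, the last two entropies sum to at most $\sS(P_h)+\sS(P_v)$. Dividing by $m^2$ and letting $m\to\infty$ gives $\sS(Q)\le s(a^h+a^v)+3\eta s$. This proves \eqref{eq:square}.

Let $N$ be the union of the neighbors of $Q$ that lie in $P$, and $N'$ the union of the other neighbors. By strong subadditivity and weak monotonicity,
\[
\sI(Q:Y|P)=\sS(Q|P)-\sS(Q|PY)\le\sS(Q|N)+\sS(Q|N')=2\sS(Q)-\sI(Q:N)-\sI(Q:N').
\]
Each of the four edges of $Q$ is shared with $N$ or with $N'$. So Lemma~\ref{lem:edges} and \eqref{eq:square} bound the right side by $o(s)$, uniformly in $N$.
\end{proof}

\subsection{Regions that meet at corners}\label{sec:corners}

We now descend through the scales toward $\cP$. At each scale, Proposition~\ref{prop:local} costs $e^{o(s)}$ and Lemma~\ref{lem:amp} gains $e^{-cs}$.

\begin{prop}\label{prop:corner}
For every $\epsilon,n$ there are $c_1,s_*>0$ with the following property. Let $X,Y,\cP$ be as in \textup{(MI)}, and suppose $|x|_\cP\ge s\ge s_*$ for all $x\in X$. Then $\sT(X,Y)\le e^{-c_1s}$. Moreover, $\omega$ satisfies \textup{(MI)}.
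\end{prop}

\begin{proof}
We may take $X$ finite. Put $\delta=\epsilon/10$, $s_j=4^js$ and $X_j=\{x\in X:|x|_\cP\ge s_j\}$. For $x\in X_j$ let $m_j(x)=\delta\sqrt{s_j|x|_\cP}$, so that $\delta s_j\le m_j(x)\le\delta|x|_\cP$. With $B(x,r)$ denoting a ball of sites, define
\[
U_j=\bigcup_{x\in X_j}B\bigl(x,m_j(x)\bigr),\qquad V_j=\Gamma\setminus\bigcup_{x\in X_j}B\bigl(x,\epsilon|x|_\cP-m_j(x)\bigr).
\]
Then $X\subseteq U_0$ and $Y\subseteq V_0$. Put $c_1=c\delta/7$, with $c$ from Lemma~\ref{lem:amp}. We prove $\sT(U_j,V_j)\le e^{-c_1s_j}$ by downward induction on $j$. For large $j$ it is trivial, since $U_j=\emptyset$. Assume it for $j+1$.

\emph{Intermediate regions.} Put $t=\lfloor\delta s_j/10\rfloor$. Let $X'$ be the union of the $t$-grid squares that meet some ball $B(x,\frac32m_j(x))$ with $x\in X_j$. Define $X''\subseteq X'$ in the same way, using only $x\in X_{j+1}$. Put
\[
Y'=\Gamma\setminus\bigcup_{x\in X_j}B\bigl(x,\epsilon|x|_\cP-\tfrac32m_j(x)\bigr).
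\]
Each square of $X'$ lies in one of the balls $B(x,2m_j(x))$, and $m_{j+1}=2m_j$. Hence
\[
U_j\subseteq X',\qquad V_j\subseteq Y'\subseteq V_{j+1},\qquad X''\subseteq U_{j+1},\qquad\dist(X',Y')\ge6\delta s_j.
\]
In particular $\sT(X'',Y')\le e^{-4c_1s_j}$.

\emph{Overlap.} The set $X'\setminus X''$ lies within $5s_j$ of $\cP$, so it consists of at most $Cn\delta^{-2}$ squares. Adding them one at a time, Proposition~\ref{prop:local} gives
\[
\sI(X'\setminus X'':Y'\,|\,X'')\le Cn\delta^{-2}\kappa(t)=o(s_j).
\]
By (A8), a channel from $X''$ to $X'$ sends $\omega_{X''}$ to $\omega_{X'}$, and sends $\omega_{X''Y'}$ to a state of fidelity $e^{-o(s_j)}$ with $\omega_{X'Y'}$. That state is within $\sT(X'',Y')$ of $\omega_{X'}\otimes\omega_{Y'}$. Applying this to finite subsets of $Y'$ and using (A6), we get
\[
\sF(X',Y')\ge e^{-o(s_j)}-e^{-2c_1s_j}\ge e^{-c_1s_j}.
\]

\emph{Amplification.} Let $z\notin X'\cup Y'$, and put $D_z=\max\{s_j,\sqrt{s_j|z|_\cP}\}$. We claim that
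\[
\dist(z,U_j\cup V_j)\ge\delta D_z/3.
\]
Note first that $m_j(x)/2\ge\delta D_z/3$ whenever $x\in X_j$ and $|x|_\cP\ge|z|_\cP/2$. Since $z\notin Y'$, it lies in $B(x,\epsilon|x|_\cP-\frac32m_j(x))$ for some $x\in X_j$. For this $x$ we have $|z|_\cP\le2|x|_\cP$ and $\dist(z,V_j)\ge m_j(x)/2$.

Since $z\notin X'$, its distance from $B(x,m_j(x))$ is at least $\max\{m_j(x)/2,\,|z-x|/3\}$ for every $x\in X_j$. If $|x|_\cP\ge|z|_\cP/2$, the first term suffices. Otherwise $|z-x|\ge|z|_\cP/2\ge D_z/2$, and the second does. This proves the claim.

Lemma~\ref{lem:amp} now gives
\[
\sF(X',Y')\,\sT(U_j,V_j)\le C\sum_{z\in\Gamma}e^{-c\delta D_z/3}\le Cn\,s_j^2e^{-c\delta s_j/3}\le e^{-2c_1s_j}.
\]
All of these estimates hold once $s$ exceeds a threshold depending only on $\epsilon$ and $n$. This completes the induction.

For (MI), take any finite $X$ as there, and define $X_j$ with $s=s_*$. Put $Z_j=X_j\setminus X_{j+1}$, which has at most $Cns_j^2$ sites. We have shown that $\sT(X_j,Y)\le e^{-c_1s_j}$. By (A7),
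\[
\sI(Z_j:Y|X_{j+1})\le Cn\,s_j^2e^{-c_1s_j/2}.
\]
These terms are summable in $j$, and $X\setminus X_0$ contributes at most $Cns_*^2$. The chain rule gives (MI).
\end{proof}

\subsection{The cone algebras}

In this subsection $\omega$ is any pure state satisfying (MI).

\begin{lem}\label{lem:split}
The split property holds for all pairs of disjoint arcs $I,J$.
\end{lem}

\begin{proof}
By (MI) with $\cP=\{0\}$, we have $\sI(I:J)<\infty$. By (A6), $\sF(I,J)>0$ and $\sT(I,J)<2$. So the factor states $\omega_{I\cup J}$ and $\omega_I\otimes\omega_J$ are not disjoint, and are therefore quasi-equivalent.
\end{proof}

\begin{lem}\label{lem:finite}
If $E$ is an arc or a two-arc set, then $[\hR(E):\cR(E)]<\infty$.
\end{lem}

\begin{proof}
Fix $r>0$. Let $Q=B(0,r)$, $Q_1=Q\cap E$ and $Q_2=Q\setminus E$. Let $N$ and $N'$ be the parts of $B(0,2r)\setminus Q$ in $E$ and in $E^c$. Let $O$ be the set of remaining sites. Then $\cR(O)=B(\cH_O)$ is a type I factor, and $\Omega$ has finite Schmidt rank across $O$.

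Let $\cP$ consist of the points of radius $r$ on the boundary rays of $E$. Suppose $x\in Q_1$ and $y\in N'$ subtend an angle $\vartheta\le\pi$ at the origin. Then $|x-y|\ge\max\{r-|x|,\,r\vartheta/\pi\}$, while $|x|_\cP\le r-|x|+r\vartheta$. So $|x-y|\ge|x|_\cP/5$, and the same inequality is clear for $y\in O$. Thus (MI) bounds $\sI(Q_1:N'O)$, and likewise $\sI(Q_2:NO)$, by $C_1=C_{1/5,4}$.

We combine these by a two-family argument, as in \cite{BPT,OAI}. By the chain rule and purity,
\[
\sI(Q:O|N)=\sI(Q_2:O|N)+\sI(Q_1:O|NQ_2)=\sI(Q_2:O|N)+\sI(Q_1:O|N')\le2C_1.
\]

As in \cite{LvL}, we now use recovery. By (A8), some channel from $N$ to $NO$ recovers $\omega_{QNO}$ from $\omega_{QN}$ with fidelity at least $e^{-C_1}$. Its dual, tensored with the identity on $Q_1$, restricts to a unital completely positive map
\[
\Phi_r\colon\hR(E)\subseteq\fA(Q_1\cup N)\otimes B(\cH_O)\longrightarrow\fA(Q_1\cup N)\subseteq\cR(E).
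\]
This map fixes $\fA(Q_1)$. By monotonicity of fidelity, every projection $p\in\hR(E)$ satisfies
\begin{equation}\label{eq:fid}
\sqrt{\omega(p)\,\omega\Phi_r(p)}+\sqrt{\omega(1-p)\,\omega\Phi_r(1-p)}\ge e^{-C_1}.
\end{equation}
Let $\Phi$ be a point-ultraweak cluster point of $\Phi_r$ as $r\to\infty$. It fixes $\fA(E)$, hence is $\fA(E)$-bimodular, and it satisfies \eqref{eq:fid}.

If $\omega\Phi$ were singular, (A5) would give projections $p$ with $\omega\Phi(p)=0$ and $\omega(p)$ arbitrarily close to $1$. This contradicts \eqref{eq:fid}. So the normal part $\Phi^{\mathrm n}$ of $\Phi$ is nonzero. It is $\fA(E)$-bimodular, so $\Phi^{\mathrm n}(1)$ is a positive scalar. After normalization, $\Phi^{\mathrm n}$ is a normal conditional expectation onto $\cR(E)$.

Exchanging the roles of $E$ and $E^c$ gives a normal conditional expectation for the commutant inclusion as well. By (A2), the index is finite.
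\end{proof}

Call an arc $I$ \emph{generic} if $\cR(I)=\bigcap_{J\Supset I}\cR(J)$. This notion, and the reason that almost all arcs are generic, come from \cite{AHD}.

\begin{lem}\label{lem:haag}
If $\omega$ is translation invariant on $\Gamma=(\mathbb Z+\frac12)^2$, then $\hR(I)=\cR(I)$ for every generic arc $I$ of length less than $\pi$.
\end{lem}

\begin{proof}
Choose $v\in\mathbb Z^2$ in the interior of the cone $I$, and put $\Lambda_n=I+nv$ for $n\in\mathbb Z$. These sets decrease, with union $\Gamma$ and empty intersection. Let $\cE_0\colon\hR(I)\to\cR(I)$ be the expectation given by Lemma~\ref{lem:finite}, and let $\cE_n$ be its translate for $\Lambda_n$.

We first show that these expectations are compatible. Let $n\le0$ and $y\in\hR(I)$. By bimodularity $\cE_n(y)$ commutes with $\fA(\Lambda_n\setminus I)$, so it lies in $\cR(\Lambda_n)\cap\hR(I)$. For $J\Supset I$, the set $F=\Lambda_n\setminus J$ is finite. So $\cE_n(y)$ lies in $\cR(J)\otimes\fA(F)$ and commutes with $\fA(F)$, which forces $\cE_n(y)\in\cR(J)$. As $I$ is generic, $\cE_n(y)\in\cR(I)$. By uniqueness, $\cE_n$ restricts to $\cE_0$. Translating, $\cE_m$ restricts to $\cE_n$ whenever $m\le n$.

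For $y\in\hR(I)$, let $y_n\in\hR(\Lambda_n)$ be its translate by $nv$. For $n\ge0$,
\[
\omega(\cE_0(y_n))=\omega(\cE_n(y_n))=\omega(\cE_0(y)).
\]
Every weak cluster point of $(y_n)$ commutes with all local operators, so $y_n\to\omega(y)1$ weakly. Since $\cE_0$ is normal, $\omega\cE_0=\omega$ on $\hR(I)$. By translation, $\omega\cE_n=\omega$ on $\hR(\Lambda_n)$ for all $n$.

Finally, let $a,b$ be local, and choose $n\le0$ with $a,b\in\fA(\Lambda_n)$. Then
\[
\omega(a^*yb)=\omega(\cE_n(a^*yb))=\omega(a^*\cE_0(y)b).
\]
Hence $y=\cE_0(y)\in\cR(I)$.
\end{proof}

\begin{prop}\label{prop:MI}
Let $\omega$ be a pure state satisfying \textup{(MI)}. Suppose that Assumptions~\ref{as:inf} and~\ref{as:ahd} hold, or that $\omega$ is translation invariant on $(\mathbb Z+\frac12)^2$. Then $\omega$ is completely rational.
\end{prop}

\begin{proof}
Let $(\psi_k)$ be dense in the unit ball of $B(\cH)_*$. The function
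\[
f(a,b)=\sum_k2^{-k}\bigl\|\psi_k|_{\cR([a,b])}\bigr\|
\]
is monotone in each variable, hence continuous almost everywhere. At a point of continuity, each $\psi_k$ has the same norm on $\cR([a,b])$ as on $\bigcap_{J\Supset[a,b]}\cR(J)$. By the Hahn--Banach theorem, $[a,b]$ is then generic.

Consider a sequence of independent uniform directions. Almost surely it is dense, meets no site, and contains no antipodal pair, and all arcs with endpoints in it are generic. Take such a sequence in Definition~\ref{def:cr}. Conditions (CR2) and (CR3) are Lemmas~\ref{lem:split} and~\ref{lem:finite}. Under Assumption~\ref{as:ahd}, (CR1) is immediate from genericity. In the translation-invariant case it follows from Lemma~\ref{lem:haag}, taking commutants for arcs longer than $\pi$.

It remains to check Assumption~\ref{as:inf} in the translation-invariant case. Translates of a local operator $a$ far into a cone converge weakly to $\omega(a)1$. A normal tracial state on the cone algebra would therefore force $\omega$ to be the trace, which is not pure.
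\end{proof}

Theorem~\ref{thm:gapped} follows from Propositions~\ref{prop:corner} and~\ref{prop:MI}.

\section{Examples}\label{sec:examples}

\subsection{SPTs and the symmetry enriched Toric Code}

Let $\omega$ be obtained from a pure product state, or from the Toric Code ground state, by a finite depth circuit on a periodic lattice. The circuit need not be translation invariant or compatible with the symmetry. Marginals on sets farther apart than a fixed distance are exactly uncorrelated, so (MI) holds. Assumptions~\ref{as:inf} and~\ref{as:ahd} hold by \cite{Naa12,Oga}. By Proposition~\ref{prop:MI}, Theorem~\ref{thm:rational} applies to every on-site symmetry of $\omega$.

In the product case there are no nontrivial anyons, so $\mu=1$. Each degree then contains exactly one irreducible class, which is invertible. For finite $G$ we obtain $\cC^f\simeq\mathrm{Vec}(G,\nu)$ for some $3$-cocycle $\nu$. This is the SPT theorem of \cite{KVW} without its hypothesis of a symmetric entangler.

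Next, let $\omega$ be any completely rational state whose anyons are those of the Toric Code. Suppose $g$ exchanges $e$ and $m$, as in the models of \cite{HBFL}. This is a case that \cite{KVW} leaves open. For an irreducible $g$-defect $\sigma$, the braidings give $e\sigma\cong\sigma e\cong m\sigma$. So $\sigma\bar\sigma$ contains $1\oplus em$, and $d(\sigma)^2\ge2$. By Remark~\ref{rem:cons} there are two irreducible $g$-defects, and $\mu=4$. Hence both have dimension $\sqrt2$.

\subsection{A symmetric state without defects}\label{sec:nodefect}

Place two qubits on each site of $(\mathbb Z+\frac12)^2$. Put the first qubits of $x$ and $-x$ in the state $(|00\rangle+|11\rangle)/\sqrt2$, and all second qubits in the state $|0\rangle$. Let the generator $g$ of $\mathbb Z_2$ act by $\sigma^x$ on every first qubit.

This state is pure and invariant, and the second qubits make the cone algebras infinite. By the commutation theorem for infinite tensor products, $\hR(X)=\cR(X)$ for every $X$. So all assumptions of \cite{KVW} hold, as do (CR1) and (CR3).

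Let $x_n=(n+\frac12,\frac12)$ and $Z_n=\sigma^z_{x_n}\sigma^z_{-x_n}$, acting on first qubits. Then $Z_n\to1$ strongly. For large $n$, a $g$-defect localized near the direction $\pi$ sends $Z_n$ to $-Z_n$, while one localized near $7\pi/4$ fixes $Z_n$. These cannot be unitarily equivalent, so there is no $g$-defect. Thus (CR2) cannot be dropped from Theorem~\ref{thm:rational}.

\section{Discussion}

For translation-invariant gapped states with an area law, we have derived the categorical structure predicted in \cite{BBCW} from the Hamiltonian. Periodic states are included, by grouping sites into cells.

Translation invariance cannot simply be omitted from Theorem~\ref{thm:gapped}, because a gapped state with a pinned non-abelian anyon violates approximate Haag duality \cite{WW}. Apart from Assumption~\ref{as:inf}, it enters only in Lemmas~\ref{lem:edges} and~\ref{lem:haag} and Proposition~\ref{prop:local}. The collar estimates of \cite{OAI} suggest that the split property and finite index persist without it, but we have not proved this.

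We also leave open whether the area law holds for every state satisfying \eqref{eq:gap}. A positive answer would remove the last entropy hypothesis from Corollary~\ref{cor:main}(a).

\appendix
\section{Results from operator algebras and quantum information}\label{app}

All factors below have separable predual. Conjugates, Frobenius reciprocity and $G$-crossed braidings are as in \cite{Lon,Mug}.

\begin{enumerate}[label=(A\arabic*)]
\item Two normal representations of a factor on separable Hilbert spaces, both with infinite commutant, are unitarily equivalent \cite{Tak}. In particular, let $M_1,M_2$ be commuting factors with $M_1\vee M_2\cong M_1\vt M_2$ naturally and with infinite commutant. Then a type I factor lies between $M_1$ and $M_2'$.

\item Let $M\subseteq\widehat M$ be an irreducible inclusion of factors. Normal faithful semifinite operator-valued weights from $\widehat M$ to $M$ are unique up to scalars, and correspond bijectively to those from $M'$ to $\widehat M'$ \cite{Haa}. So there is at most one normal conditional expectation $\cE$, and the index $\mu$ is finite exactly when both inclusions admit one. The two inclusions have the same index \cite{Kos}.

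If $M$ is infinite, $\mu$ is the least constant with $\cE(x)\ge\mu^{-1}x$ for all $x\ge0$. If $\mu<\infty$, there is a finite \emph{basis} $(b_i)\subset\widehat M$, meaning that $y=\sum_ib_i\cE(b_i^*y)$ for all $y\in\widehat M$. It satisfies $\sum_ib_ib_i^*=\mu$. The dual expectation on the basic construction is faithful and sends the Jones projection to $\mu^{-1}$ \cite{PP,Kos}.

\item An irreducible finite-index endomorphism of an infinite factor has an irreducible conjugate of the same dimension. The square of the dimension is the index, and dimension is multiplicative under tensor products \cite{Lon}.

\item Let $M\subseteq\widehat M$ be an irreducible inclusion of infinite factors of index $\mu<\infty$. For irreducible $\tau\in\End(M)$, put $\cW_\tau=\{w\in\widehat M:wx=\tau(x)w\text{ for all }x\in M\}$. Only finitely many classes have $\cW_\tau\ne0$. Moreover $\mu=\sum_{[\tau]}d(\tau)\dim\cW_\tau$ and $\widehat M=\sum_{[\tau]}M\cW_\tau$ \cite{ILP}.

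\item The range of a normal conditional expectation on a type I factor is atomic. A completely positive map between von Neumann algebras is uniquely the sum of a normal and a singular one, and both parts inherit bimodule properties \cite{Tom}. For a singular state, every nonzero projection dominates a nonzero null projection \cite{Tak}. Hence there are null projections increasing to $1$.

\item We use strong subadditivity, weak monotonicity $\sS(A|B)+\sS(A|C)\ge0$, and $|\sS(A|B)|\le\sS(A)$. Fidelity is monotone under channels and satisfies
\[
\sF(X,Y)\ge e^{-\sI(X:Y)/2},\qquad\|\varphi-\psi\|_1\le2\sqrt{1-\sF(\varphi,\psi)^2},\qquad|\sF(\varphi,\psi)-\sF(\varphi,\psi')|\le\|\psi-\psi'\|_1^{1/2}.
\]

\item Conditional entropy is continuous, uniformly in the conditioning system \cite{Win}:
\[
|\sS(A|B)_\varphi-\sS(A|B)_\psi|\le C\,\|\varphi-\psi\|_1^{1/2}\,(1+\log\dim A).
\]

\item For every finite-dimensional state $\varphi_{ABC}$ there is a channel $\mathcal N$ from $B$ to $BC$, depending only on $\varphi_{BC}$, with $\mathcal N(\varphi_B)=\varphi_{BC}$ and $\sF(\varphi_{ABC},\mathcal N(\varphi_{AB}))\ge e^{-\sI(A:C|B)/2}$ \cite{JRSWW}.

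\item Let $a\in\fA(X)$ and $b\in\fA(Y)$ have norm at most $1$, with $X$ finite and disjoint from $Y$. For a uniformly bounded finite-range interaction, and for any subfamily of its terms, $\|[a,\alpha_t(b)]\|\le C|X|e^{v|t|-\dist(X,Y)}$. In a gapped ground state, $|\omega(ab)-\omega(a)\omega(b)|\le C|X|e^{-c\dist(X,Y)}$ \cite{NS}.
\end{enumerate}

\end{document}
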